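\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\DGL}{\Delta_{GL}}
\newcommand{\DGLb}{\bar{\Delta}_{GL}}
\newcommand{\DR}{\Delta_{R}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ds}{\,\mathrm{d}\sigma}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Lem}[Th]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}
\newtheorem{Not}[Th]{Notation}
\numberwithin{equation}{section}

\begin{document}
\title[Convex hypersurfaces of constant Levi curvature]{Closed convex hypersurfaces of constant\\ Levi curvature in $\bC^2$ are spheres}
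\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth bounded convex domain in $\bC^2$ whose boundary has constant Levi curvature is a ball. This answers the Alexandrov problem for the Levi curvature for convex domains of $\bC^2$, with no symmetry assumption. The proof combines an integral formula for the Rumin Laplacian of the embedding with a sharp estimate for the inradius of a convex body in terms of its curvatures in complex tangent directions.
\end{abstract}

\maketitle

\section*{Introduction}
The characterization of spheres by their curvature is one of the oldest themes of global differential geometry. A closed connected surface of constant mean curvature in $\bR^3$ is round if it is convex (Liebmann), star-shaped (Jellett), or just embedded (Alexandrov). A proof in all dimensions, due to Reilly and Ros \cite{Re,Ro}, compares two facts about a domain $\Omega\subset\bR^N$ whose boundary $M$ has normalized mean curvature one. An integral formula for the Hessian of a solution of a Dirichlet problem gives
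\[
N|\Omega|\leq|M|, \tag{*}
\]
with equality only for balls, and Minkowski's formula shows that equality holds.

For a real hypersurface of $\bC^2$ the corresponding invariant is the Levi curvature $K$, the mean of the normal curvatures in the complex tangent directions (see \cite{BG}). The Alexandrov problem for the Levi curvature asks whether a smooth bounded domain with constant $K$ must be a ball. The classical proofs do not apply. Reflections in real hyperplanes do not preserve $K$, so the method of moving planes is not available, and Minkowski's formula becomes false if the mean curvature is replaced by $K$.

Positive answers are known under additional hypotheses. Hounie and Lanconelli treated Reinhardt domains in $\bC^2$, and a class of Reinhardt domains in higher dimension \cite{HL1,HL2}. Klingenberg \cite{Kl} imposed a further condition on the second fundamental form, and Monti and Morbidelli \cite{MoM} classified Levi umbilical hypersurfaces in higher dimension. Martino and Montanari \cite{MM} showed that (*) remains true for the Levi curvature, and deduced rigidity from a pointwise comparison between $K$ and the mean curvature. Martino and Tralli proved a theorem of Jellett type in $\bC^2$, with applications to domains with circular symmetries \cite{MT1}, and studied Minkowski formulas adapted to the complex structure \cite{MT2}. To our knowledge the problem has remained open even for convex domains in $\bC^2$.

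The purpose of this paper is to settle that case: a smooth bounded convex domain in $\bC^2$ with constant Levi curvature is a ball.

The problem is related to work of Altomani and Lawn \cite{AL}. They consider CR pluriharmonic immersions $f$ of a three-dimensional CR manifold into $\bR^4$ which are isometric for a Webster metric. They observe that the Laplacian $\DR f$ of the Rumin complex is then the Gauss map, and by differentiating it in a complex frame they find only a sphere and a cylinder. The inclusion of a hypersurface of constant positive Levi curvature is CR pluriharmonic and, after scaling, isometric on the contact planes. It need not be isometric in the Reeb direction, and the defect is measured by the tangential part of $\DR f$. We show by integration that the defect vanishes.

Section 1 contains the definitions. In section 2 we compute the structure equations and the Laplacian of the embedding, which satisfies $\|\DR f\|\geq1$. In section 3 we prove that, for $K=1$,
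\[
\int_M\|\DR f\|^2\ds=4|\Omega|-\int_M\Big(p-\frac12\Big)|s|^2\ds, \tag{**}
\]
where $p$ is the support function and $1\pm|s|$ are the extreme normal curvatures in complex tangent directions. In view of (*), it remains to find an origin for which $p\geq1/2$.

This is done in section 4. We show that a convex body whose curvatures in complex tangent directions are at most $1/\rho$ contains a ball of radius $\rho$, however large the remaining curvature may be. The proof uses the symplectic form to orient the complete graph on the contact points of a largest inscribed ball.

In section 5 we obtain the main result, Theorem~\ref{th:main}, together with a sharp lower bound for the volume of convex domains with $K\leq1$. We do not solve the Alexandrov problem in full generality. For nonconvex domains in $\bC^2$ we have to assume $p\geq1/2$, and in higher dimension we obtain rigidity only for $5/8\leq p\leq3$ (Proposition~\ref{prop:higher}).

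\section{Real hypersurfaces and Levi curvature}
We fix the conventions on hypersurfaces and support functions.

\begin{Not}
We write $(u,v)=\sum u_j\bar v_j$ for the hermitian product of $\bC^{n+1}$, $n\geq1$, and $\langle u,v\rangle=\Re(u,v)$ for the Euclidean one, with norm $\|\cdot\|$. Throughout, $\Omega\subset\bC^{n+1}$ is a bounded domain with smooth connected boundary $M$. We denote by $f\colon M\to\bC^{n+1}$ the inclusion, by $\nu$ the outer unit normal, by $A=\di\nu$ the shape operator, and by $\di\sigma$ the Riemannian volume form of $M$. The volumes of $\Omega$ and $M$ are $|\Omega|$ and $|M|$.
\end{Not}

The vector field $T=\ii\nu$ is tangent to $M$, and its orthogonal complement $H\subset TM$ is the bundle of complex tangent vectors.

\begin{Def}
The \emph{characteristic curvature} $k$ and the \emph{Levi curvature} $K$ of $M$ are
\[
k=\langle AT,T\rangle,\qquad K=\frac1{2n}(\tr A-k).
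\]
For $n\geq2$ the function $K$ is also called the \emph{Levi mean curvature}.
\end{Def}

Thus a sphere of radius $R$ has $K=k=1/R$.

\begin{Def}
The \emph{support function of $M$} is $p=\langle f,\nu\rangle$. If $\Omega$ is convex, the \emph{support function of $\Omega$} is $h(v)=\max_{x\in M}\langle x,v\rangle$, defined for unit vectors $v$.
\end{Def}

The divergence theorem gives $\int_Mp\ds=(2n+2)|\Omega|$. If $\Omega$ is convex, then $A\geq0$ and $p=h\circ\nu$, and $\Omega$ contains the open ball of radius $r$ about the origin if and only if $h\geq r$.

\begin{Rem}\label{rem:far}
At a point of $M$ farthest from the origin we have $p=\|f\|>0$ and $A\geq p^{-1}\Id$, hence $Kp\geq1$. In particular a constant Levi curvature is positive, and can be normalized to $1$ by a dilation.
\end{Rem}

\section{Three dimensional hypersurfaces}
In this section $n=1$.

\subsection{Structure equations}
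Set $e=(-\bar\nu_2,\bar\nu_1)$. Then $(e,\nu)$ is a unitary frame of $\bC^2$ defined on all of $M$, and $H=\bC e$. There are complex $1$-forms $\zeta,\eta$ and real $1$-forms $\theta,\gamma$ on $M$ such that
\begin{equation}\label{eq:frame}
\di f=\zeta\, e+\ii\theta\,\nu,\qquad
\di\nu=\eta\, e+\ii\gamma\,\nu,\qquad
\di e=-\ii\gamma\, e-\bar\eta\,\nu .
\end{equation}
The forms $\zeta,\bar\zeta,\theta$ are a coframe, with dual frame $(Z,\bar Z,T)$. We orient $M$ as the boundary of $\Omega$ and put
\[
\mu=\zeta\wedge\bar\zeta\wedge\theta,\qquad\text{so that}\qquad \di\sigma=\frac\ii2\,\mu .
\]
Exterior differentiation of the first two equations in \eqref{eq:frame} gives
\begin{equation}\label{eq:structure}
\begin{aligned}
\di\zeta&=\ii\gamma\wedge\zeta-\ii\eta\wedge\theta, &\qquad
\di\theta&=\ii\zeta\wedge\bar\eta+\ii\theta\wedge\gamma,\\
\di\eta&=2\ii\gamma\wedge\eta, &
\di\gamma&=\ii\eta\wedge\bar\eta .
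\end{aligned}
\end{equation}
Since $\di\theta$ is real,
\begin{equation}\label{eq:sym}
\zeta\wedge\bar\eta+\bar\zeta\wedge\eta+2\theta\wedge\gamma=0 .
\end{equation}
It follows that
\begin{equation}\label{eq:coeff}
\eta=K\zeta+s\bar\zeta+m\theta,\qquad
\gamma=k\theta+\tfrac12(\bar m\zeta+m\bar\zeta),
\end{equation}
with real functions $K,k$ and complex functions $s,m$. By \eqref{eq:frame},
\begin{equation}\label{eq:normalcurv}
AT=me+kT,\qquad
\langle A(ze),ze\rangle=K|z|^2+\Re(s\bar z^2)\quad(z\in\bC).
\end{equation}
Hence $K$ and $k$ are the curvatures defined in section 1, and the normal curvatures along $H$ range from $K-|s|$ to $K+|s|$. Inserting \eqref{eq:coeff} in \eqref{eq:structure} we get
\begin{equation}\label{eq:dtheta}
\di\theta=\ii K\zeta\wedge\bar\zeta+\tfrac\ii2(\bar m\zeta-m\bar\zeta)\wedge\theta,
\end{equation}
and
\begin{equation}\label{eq:threeforms}
\begin{gathered}
\theta\wedge\di\theta=2K\ds,\qquad
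\theta\wedge\di\gamma=2(K^2-|s|^2)\ds,\\
\gamma\wedge\di\theta=(2Kk-|m|^2)\ds .
\end{gathered}
\end{equation}

\subsection{The Laplacian of the embedding}
Assume $K>0$, so that $\theta$ is a contact form. The Laplacians of the complexes of Rumin \cite{Ru} and Garfield-Lee \cite{GL} are computed in \cite[\S2]{AL}. We only need them on functions, where the following description may serve as a definition.

\begin{Def}
For a smooth function $g$ on $M$, the \emph{Garfield-Lee Laplacian} $\DGL g$, its conjugate $\DGLb g$, and the \emph{Rumin Laplacian} $\DR g=\DGL g+\DGLb g$ are determined by
\[
\di(\bar Zg\,\bar\zeta\wedge\theta)=-(\DGL g)\,K\mu,\qquad
\di(Zg\,\zeta\wedge\theta)=(\DGLb g)\,K\mu .
\]
\end{Def}

\begin{Prop}\label{prop:laplacian}
The embedding $f$ satisfies
\[
\DR f=\nu+\frac{\ii m}{2K}\,e,\qquad \|\DR f\|^2=1+\frac{|m|^2}{4K^2}.
\]
\end{Prop}
\begin{proof}
By \eqref{eq:frame} we have $\bar Zf=0$. Thus $\DGL f=0$ and $Zf\,\zeta\wedge\theta=\di f\wedge\theta$. From \eqref{eq:dtheta} we obtain
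$\di(\di f\wedge\theta)=-\di f\wedge\di\theta=(K\nu+\frac\ii2me)\mu$.
\end{proof}

\begin{Rem}
In the normalization of \cite{AL}, the Webster metric of $\theta$ is $2K|\zeta+\frac m{2K}\theta|^2+\theta^2$, while the induced metric is $|\zeta|^2+\theta^2$. They agree on $H$ if and only if $K=1/2$. They agree on $TM$, as is assumed in \cite{AL}, if and only if moreover $m=0$, that is $\DR f=\nu$.
\end{Rem}

\section{Integral formulas}
\subsection{Hypersurfaces of $\bC^2$}
We begin with two identities. Formulas of this kind belong to hermitian integral geometry \cite{BF,Wa}, and second Minkowski formulas for real hypersurfaces are the subject of \cite{MT2}. We claim no novelty for them, and give a direct proof.

\begin{Lem}\label{lem:minkowski}
For every $\Omega\subset\bC^2$ we have
\begin{align}
\int_M(K^2-|s|^2)\ds&=\int_M\big(Kk-\tfrac12|m|^2\big)\ds,\label{eq:M1}\\
2\int_Mp\,(K^2-|s|^2)\ds&=\int_M(K+k)\ds .\label{eq:M2}
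\end{align}
\end{Lem}
\begin{proof}
The first identity follows from \eqref{eq:threeforms} and Stokes' theorem applied to $\theta\wedge\gamma$.

For the second one write $f=ye+P\nu$, where $y=(f,e)$ and $P=(f,\nu)$. Then $\Re P=p$, and \eqref{eq:frame} gives
\[
\di y=\zeta+\ii y\gamma-P\eta,\qquad \di P=\ii\theta+y\bar\eta-\ii P\gamma .
\]
Consider the $3$-forms
\[
B=P\,\eta\wedge\bar\eta\wedge\theta,\qquad
C=P\,\zeta\wedge\bar\eta\wedge\gamma,\qquad
Y=y\,\gamma\wedge\bar\eta\wedge\theta .
\]
Multiplying \eqref{eq:sym} by $\gamma$ and by $\bar\eta$ we find
\[
P\,\eta\wedge\bar\zeta\wedge\gamma=C,\qquad y\,\bar\zeta\wedge\eta\wedge\bar\eta=-2Y.
\]
With these relations, \eqref{eq:structure} and \eqref{eq:coeff} yield
\begin{align*}
\di(y\,\bar\eta\wedge\theta)&=K\mu-B-2\ii Y,\\
\di(y\,\bar\zeta\wedge\gamma)&=k\mu-C+3\ii Y,\\
\di(-\ii P\,\theta\wedge\gamma)&=C-B-\ii Y .
\end{align*}
The sum $(K+k)\mu-2B$ is therefore exact. Since $B=P(K^2-|s|^2)\mu$, we obtain \eqref{eq:M2} by multiplying by $\ii/2$, integrating, and taking the real part.
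\end{proof}

\begin{Prop}\label{prop:identity}
For every $\Omega\subset\bC^2$ we have
\begin{multline}\label{eq:identity}
8|\Omega|-\int_M(1+K)\ds\\
=\int_M\Big((2p-1)(1-K^2+|s|^2)+k(1-K)+\tfrac12|m|^2\Big)\ds .
\end{multline}
If $K=1$, then {\rm(**)} holds.
\end{Prop}
\begin{proof}
By \eqref{eq:M2} and \eqref{eq:M1} respectively,
\begin{align*}
\int_M2p\,(1-K^2+|s|^2)\ds&=8|\Omega|-\int_M(K+k)\ds,\\
\int_M(1-K^2+|s|^2)\ds&=\int_M\big(1-Kk+\tfrac12|m|^2\big)\ds .
\end{align*}
The difference of these equations is \eqref{eq:identity}. For $K=1$ we divide \eqref{eq:identity} by $2$ and use Proposition~\ref{prop:laplacian}.
\end{proof}

The next inequality and its proof are due to Martino and Montanari \cite{MM}. We include the argument for completeness.

\begin{Lem}\label{lem:reilly}
If $\Omega\subset\bC^2$ and $K=1$, then $4|\Omega|\leq|M|$.
\end{Lem}
\begin{proof}
Let $u\in C^\infty(\overline\Omega)$ solve $\Delta u=4$ in $\Omega$ and $u=0$ on $M$, where $\Delta=4\sum\partial_j\partial_{\bar j}$. Along $M$ we have $\nabla u=w\nu$ for a function $w$ with $\int_Mw\ds=4|\Omega|$. The form $\lambda=\langle\ii\nabla u,\cdot\,\rangle$ restricts to $w\theta$ on $M$, and $\di\lambda=2\ii\partial\bar\partial u$. The hermitian matrix $(u_{j\bar l})$ has trace $1$, so its determinant is at most $1/4$. By \eqref{eq:threeforms} and Stokes' theorem,
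\[
2\int_Mw^2\ds=\int_M\lambda\wedge\di\lambda=32\int_\Omega\det(u_{j\bar l})\leq8|\Omega| .
\]
Hence $0\leq\int_M(w-1)^2\ds\leq|M|-4|\Omega|$.
\end{proof}

\subsection{Higher dimensions}
For $n\geq2$ the trace-free part of the Levi form contributes a further term, and the method requires an upper bound for $p$ as well. The following result is not used later.

\begin{Prop}\label{prop:higher}
Let $\Omega\subset\bC^{n+1}$, $n\geq2$. If $K=1$ and $5/8\leq p\leq3$ on $M$, then $\Omega$ is a unit ball.
\end{Prop}
\begin{proof}
Decompose the compression of $A$ to $H$ as $A_++A_-$, with $A_+$ complex linear and $A_-$ antilinear. Using real Hilbert-Schmidt norms, set
\[
\alpha=|A_+-\Id|^2=|A_+|^2-2n,\qquad\beta=|A_-|^2,\qquad|m|^2=\|AT\|^2-k^2 .
\]
Let $\varphi X$ be the tangential part of $\ii X$, and $\nabla$ the Levi-Civita connection of $M$. Then $\nabla T=\varphi A$ and $\Div T=0$. Put
\[
E=\Ric(T,T)=k\tr A-\|AT\|^2=2nk-|m|^2
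\]
and $F=-\tr(\varphi A\varphi A)=2n+\alpha-\beta$. The Ricci identity gives
\begin{equation}\label{eq:ricci}
\Div(\nabla_TT)=E-F .
\end{equation}

Under a variation with velocity $u\nu$, the second fundamental form varies by $-\nabla^2u+u\langle A\,\cdot,A\,\cdot\rangle$, and $T$ varies by $-\varphi\nabla u-uAT$. Therefore
\[
\dot k=-TTu+3\langle\nabla_TT,\nabla u\rangle-u\|AT\|^2,
\]
and by \eqref{eq:ricci} the first variation of $\int_Mk\ds$ is $\int_Mu(3F-2E)\ds$. Dilations have normal velocity $p$, so
\begin{equation}\label{eq:dilation}
2n\int_Mk\ds=\int_Mp\,(3F-2E)\ds .
\end{equation}
We also use the classical Minkowski formulas
\begin{equation}\label{eq:classical}
\begin{aligned}
(2n+1)|M|&=\int_Mp\tr A\ds,\\
2n\int_M\tr A\ds&=\int_Mp\,\big((\tr A)^2-|A|^2\big)\ds .
\end{aligned}
\end{equation}

Let $D=\int_M(1-p)\ds$ and $I=2n\int_M(k-1)\ds$. The first formula in \eqref{eq:classical} reads $\int_Mpk\ds=|M|+2nD$. Then \eqref{eq:ricci}, \eqref{eq:dilation}, and the second formula in \eqref{eq:classical} give respectively
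\begin{align*}
I&=\int_M(|m|^2+\alpha-\beta)\ds,\\
I&=-2n(4n+3)D+\int_Mp\,(2|m|^2+3\alpha-3\beta)\ds,\\
I&=2n(2n+1)D-\int_Mp\,(2|m|^2+\alpha+\beta)\ds .
\end{align*}
Eliminating $I$ and $D$, we see that the function
\[
\big(3n+2+(2n+2)p\big)|m|^2+(3n+2-np)\,\alpha+\big((5n+3)p-3n-2\big)\beta
\]
has integral zero. Its three coefficients are positive, so $|m|=\alpha=\beta=0$. Then $\nabla_TT=0$, and \eqref{eq:ricci} gives $k=1$. Thus $A=\Id$, and $f-\nu$ is constant.
\end{proof}

\section{Convexity and inscribed balls}
By Blaschke's rolling theorem, a convex body with all normal curvatures at most $1/\rho$ contains a ball of radius $\rho$. We show that for this conclusion it is enough to control the complex tangent directions.

\begin{Th}\label{th:inradius}
Let $\Omega\subset\bC^{n+1}$, $n\geq1$, be a smooth bounded convex domain, and let $\rho>0$. Assume that
\begin{equation}\label{eq:bound}
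\langle AX,X\rangle\leq\rho^{-1}\|X\|^2\qquad\text{for all }X\in H .
\end{equation}
Then $\Omega$ contains an open ball of radius $\rho$.
\end{Th}

We need two lemmas. The first one is a comparison along the great circles which are tangent to the contact structure of the unit sphere.

\begin{Lem}\label{lem:support}
Assume \eqref{eq:bound} and $A>0$. Let $v_0$ be a unit vector, and $x_0\in M$ the point with outer normal $v_0$. Then every unit vector $v$ with $\langle\ii v,v_0\rangle=0$ satisfies
\[
h(v)\geq\langle x_0-\rho v_0,v\rangle+\rho .
\]
\end{Lem}
\begin{proof}
There is a unit vector $w$, orthogonal to $v_0$ and $\ii v_0$, such that $v$ lies on the half circle $v_t=v_0\cos t+w\sin t$, $0\leq t\leq\pi$. The Gauss map is a diffeomorphism, so $x_t=\nu^{-1}(v_t)$ is a smooth curve, with $\dot x_t=A^{-1}\dot v_t$. The unit vector $\dot v_t$ is orthogonal to $v_t$ and $\ii v_t$, and hence belongs to $H_{x_t}$.

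Let $g(t)=h(v_t)=\langle x_t,v_t\rangle$. Then $g'=\langle x_t,\dot v_t\rangle$, and by the Cauchy-Schwarz inequality
\[
g''+g=\langle A^{-1}\dot v_t,\dot v_t\rangle\geq\langle A\dot v_t,\dot v_t\rangle^{-1}\geq\rho .
\]
For $0\leq t\leq\pi$ we conclude that
\begin{align*}
g(t)&=g(0)\cos t+g'(0)\sin t+\int_0^t\sin(t-\tau)\,(g''+g)(\tau)\,\di\tau\\
&\geq\langle x_0,v_t\rangle+\rho(1-\cos t).
\end{align*}
This is the statement, because $\cos t=\langle v_0,v_t\rangle$.
\end{proof}

\begin{Lem}\label{lem:cycle}
Let $\mathcal C$ be a set of unit vectors of $\bC^{n+1}$, $n\geq1$, whose convex hull contains $0$. Then there are distinct $v_1,\dots,v_q\in\mathcal C$ with $q\in\{2,3\}$, numbers $b_1,\dots,b_q>0$ and $t\geq0$, and a unit vector $v_0$, such that
\[
\sum_{j=1}^qb_jv_j=tv_0,\qquad\langle\ii v_j,v_0\rangle=0\quad\text{for }j=1,\dots,q .
\]
\end{Lem}
\begin{proof}
Write $0=\sum_{j=1}^Na_jv_j$, with $a_j>0$ and distinct $v_j\in\mathcal C$. Necessarily $N\geq2$. The matrix $\omega_{jl}=\langle\ii v_j,v_l\rangle$ is antisymmetric, and $\sum_la_l\omega_{jl}=0$ for each $j$.

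If an entry off the diagonal vanishes, say $\omega_{12}=0$, we set $q=2$ and $w=v_1+v_2$.

Otherwise we draw an arrow from $j$ to $l$ when $\omega_{jl}>0$. Any two indices are joined by exactly one arrow. Since $\sum_la_l\omega_{jl}=0$, some arrow leaves each index, and so there is a directed cycle. A shortest one has length three, as any chord of a longer cycle would produce a shorter directed cycle. After renumbering, $\omega_{12}$, $\omega_{23}$, and $\omega_{31}$ are positive. We set $q=3$ and
\[
w=\omega_{23}v_1+\omega_{31}v_2+\omega_{12}v_3 .
\]

In both cases $\langle\ii v_j,w\rangle=0$ for $j\leq q$. If $w\neq0$ we take $t=\|w\|$ and $v_0=w/t$. If $w=0$ we take $t=0$ and any unit vector $v_0$ orthogonal to $\ii v_1,\dots,\ii v_q$. Such a vector exists because $q<2n+2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:inradius}]
Suppose first that $A>0$. Place the origin at the center of a largest ball contained in $\Omega$, and let $r$ be its radius. Then $h\geq r$, and the compact set $\mathcal C=\{h=r\}$ contains $0$ in its convex hull. Indeed, otherwise some vector $a$ would satisfy $\langle a,v\rangle<0$ for all $v\in\mathcal C$. For small $\varepsilon>0$ we would then have $h(v)-\langle\varepsilon a,v\rangle>r$ on the whole unit sphere, and $\Omega$ would contain a larger ball centered at $\varepsilon a$.

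Apply Lemma~\ref{lem:cycle} to $\mathcal C$, and set $b=\sum b_j$. Since the $v_j$ are distinct unit vectors, $t<b$. By Lemma~\ref{lem:support},
\[
rb=\sum_{j=1}^qb_jh(v_j)\geq\langle x_0-\rho v_0,tv_0\rangle+\rho b
=t\big(h(v_0)-\rho\big)+\rho b\geq t(r-\rho)+\rho b .
\]
Thus $(r-\rho)(b-t)\geq0$, and $r\geq\rho$.

In the general case assume $0\in\Omega$, and let $G$ be the Minkowski functional of $\Omega$, which is convex, and smooth away from $0$. For $\varepsilon>0$ the domain
\[
\Omega_\varepsilon=\{z\mid G(z)^2+\varepsilon\|z\|^2<1\}\subset\Omega
\]
has positive definite shape operator, and its boundary converges smoothly to $M$ as $\varepsilon\to0$. Hence it satisfies \eqref{eq:bound} with constants $\rho_\varepsilon\to\rho$. By the first case the inradius of $\Omega$ is at least $\rho_\varepsilon$, and we pass to the limit.
\end{proof}

\begin{Cor}\label{cor:half}
Let $\Omega\subset\bC^2$ be convex, with $K\leq1$. Then, after a translation, $p\geq1/2$ on $M$.
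\end{Cor}
\begin{proof}
By \eqref{eq:normalcurv} convexity implies $|s|\leq K$. The normal curvatures along $H$ are then at most $K+|s|\leq2$, and Theorem~\ref{th:inradius} applies with $\rho=1/2$.
\end{proof}

\begin{Rem}
Boundedness is essential here. Consider a real $2$-plane in $\bC^2$ with K\"ahler angle $\vartheta\in(0,\pi/2]$. The tube of radius $r$ around it has $\tr A=1/r$ and $k=r^{-1}\cos^2\vartheta$. For $r=\frac12\sin^2\vartheta$ it is a convex hypersurface with $K=1$, and $r$ can be arbitrarily small.
\end{Rem}

\section{A characterization of the sphere}
We return to $n=1$ and state the main results.

\begin{Th}\label{th:main}
Let $\Omega\subset\bC^2$ be a bounded domain whose boundary $M$ is smooth, connected, and of constant Levi curvature $K$. Assume one of the following conditions:
\begin{enumerate}[\rm(1)]
\item $\Omega$ is convex;
\item there is a point $z_0\in\bC^2$ such that $\langle z-z_0,\nu(z)\rangle\geq\frac1{2K}$ for all $z\in M$.
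\end{enumerate}
Then $\Omega$ is a ball of radius $1/K$.
\end{Th}

\begin{Rem}
The cylinder $\{(\Re z_1)^2+(\Re z_2)^2=1/4\}$, which up to scale is the second example in the classification of \cite{AL}, is convex and has $K=|s|=1$ and $p=1/2$. It satisfies (1), and (2) with equality, so compactness cannot be dropped in either case.
\end{Rem}

An upper bound on the Levi curvature is enough for a sharp inequality.

\begin{Th}\label{th:inequality}
Let $\Omega\subset\bC^2$ be a smooth bounded convex domain with $K\leq1$. Then
\[
|M|+\int_MK\ds\leq8|\Omega|,
\]
and equality holds if and only if $\Omega$ is a unit ball.
\end{Th}

Both proofs end with the same step.

\begin{Lem}\label{lem:rigidity}
Let $\Omega\subset\bC^2$. Assume that $K\leq1$, $m=0$, and $p\geq1/2$ on $M$, and that $K=1$ and $s=0$ wherever $p>1/2$. Then $\Omega$ is a unit ball.
\end{Lem}
\begin{proof}
By Remark~\ref{rem:far} the open set $\{p>1/2\}$ is not empty. Let $U$ be one of its components. On $U$ we have $\eta=\zeta$ and $\gamma=k\theta$. Hence $\theta\wedge\di\gamma=k\,\theta\wedge\di\theta$, and \eqref{eq:threeforms} gives $k=1$. By \eqref{eq:frame} and continuity, $\di\nu=\di f$ on $\overline U$, and $f-\nu$ is equal there to a constant vector $c$.

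At a boundary point $x$ of $U$ the function $p$ attains its minimum $1/2$. Thus
\[
0=\di p=\langle f,\di\nu\rangle=\langle f,\di f\rangle\qquad\text{at }x,
\]
so $f(x)$ is normal to $M$. This gives $f(x)=\nu(x)/2=-c$. Therefore $\partial U$ has at most one point, and $M\setminus\partial U$ is connected. As $U$ is open and closed in $M\setminus\partial U$, we get $\overline U=M$. Hence $M$ is the unit sphere centered at $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Remark~\ref{rem:far} we may assume $K=1$. After a translation we have $p\geq1/2$, by Corollary~\ref{cor:half} in case (1) and by assumption in case (2). Proposition~\ref{prop:laplacian}, Proposition~\ref{prop:identity}, and Lemma~\ref{lem:reilly} give
\[
|M|\leq\int_M\|\DR f\|^2\ds=4|\Omega|-\int_M\Big(p-\frac12\Big)|s|^2\ds\leq4|\Omega|\leq|M| .
\]
All these inequalities are then equalities. The first one shows that $m=0$, and the second one that $s=0$ wherever $p>1/2$. We conclude by Lemma~\ref{lem:rigidity}.
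\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:inequality}]
By Corollary~\ref{cor:half} we may assume $p\geq1/2$. Since $0\leq K\leq1$ and $k\geq0$, the three terms on the right of \eqref{eq:identity} are nonnegative, which proves the inequality. If equality holds they all vanish, and Lemma~\ref{lem:rigidity} applies. Conversely, for a unit ball both sides are equal to $4\pi^2$.
\end{proof}

\end{document}
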